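\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tors}{tors}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cga}[2]{#1[\![#2]\!]}

\title[A $p$-adic Cheeger--M\"uller theorem]
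{A $p$-adic Cheeger--M\"uller theorem and the $p$-adic volume of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express the $p$-adic volume of a closed three-manifold through the homology of its finite covers. In a congruence tower of type $\SL_2(\bbZ_p)$ with bounded mod $p$ Betti numbers, the order of the first homology group, divided by the degree of the cover, converges $p$-adically to the $p$-adic volume times a root of unity. This applies to the hyperbolic tower of Calegari and Dunfield. For other towers of rational homology spheres with non-zero $p$-adic volume, the formula acquires one further factor from Iwasawa theory.

The proof rests on a $p$-adic counterpart of the Cheeger--M\"uller theorem. For a compact $p$-adic Lie group of dimension at least two, Reidemeister torsion converges, up to a root of unity, to the torsion of the complex of invariant differential forms.
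\end{abstract}

\maketitle

\section{Introduction}
Throughout, $p$ is a prime. Let $M$ be a closed oriented hyperbolic three-manifold with fundamental group $\Gamma$. The volume of $M$ is the Borel regulator of a class in the $K$-theory of a number field. The same class has $p$-adic Borel regulators, the \emph{$p$-adic volumes} of $M$; see \cite{HK,Liu}. The real volume is expected to govern the homology of congruence covers. For arithmetic $M$ and an exhausting congruence tower $M_n$ with groups $\Gamma_n$, Bergeron and Venkatesh \cite{BV} conjecture that
\[
\lim_{n\to\infty}\frac{\log|\tors H_1(M_n;\bbZ)|}{|\Gamma:\Gamma_n|}=\frac{\vol(M)}{6\pi}.
\]
The bridge between the two sides is the theorem of Cheeger and M\"uller \cite{Cheeger,Muller}, which computes Reidemeister torsion from differential forms.

We treat the corresponding $p$-adic problem: to relate the orders of these groups, viewed as $p$-adic numbers, to a $p$-adic regulator. For cyclotomic towers of abelian number fields, Ozaki \cite{Ozaki} found relations between $p$-adic limits of class numbers and of $p$-adic regulators. Ueki and Yoshizaki \cite[\S4]{UY} proposed to look for topological analogues. We give one for three-manifolds.

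\subsubsection*{The volume formula}
Let $X$ be a finite connected CW-complex with fundamental group $\Gamma$. A \emph{$p$-adic tower} over $X$ is given by a homomorphism $\varphi\colon\Gamma\to G$ with dense image in a compact $p$-adic Lie group, together with an open normal uniform subgroup $G_0\leq G$. We put $G_n=G_0^{p^n}$ and $\Gamma_n=\varphi^{-1}(G_n)$, and we write $X_n$ for the cover with fundamental group $\Gamma_n$. The Lie algebra of $G$ is denoted by $\fg$.

The tower has \emph{type $A_1$} if $\fg$ is simple of dimension three. This holds if $G$ is open in $\SL_2(\bbQ_p)$ or in the norm one group of the quaternion division algebra over $\bbQ_p$. In this case the Killing form $\kappa$ defines a $3$-form
\[
\nu(Y_1,Y_2,Y_3)=\tfrac12\kappa(Y_1,[Y_2,Y_3]),
\]
which equals $2\tr(Y_1[Y_2,Y_3])$ on $\fsl_2$. The Lazard isomorphism turns it into a class $\nu\in H^3(G,\bbQ_p)$. For a closed connected oriented three-manifold $M$ we set
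\[
\vol_p(M,\varphi)=\langle\varphi^*\nu,[M]\rangle\in\bbQ_p .
\]

\begin{theorem}\label{thm:volume}
Let $(M_n)$ be a $p$-adic tower of type $A_1$ over a closed connected oriented three-manifold $M$. Assume that $\dim H_1(M_n;\bbF_p)$ is bounded. Then every $M_n$ is a rational homology sphere, $\vol_p(M,\varphi)\neq0$, and there is a root of unity $\zeta\in\bbZ_p^\times$ such that
\[
\lim_{n\to\infty}\frac{|H_1(M_n;\bbZ)|}{|\Gamma:\Gamma_n|}=\zeta\,\vol_p(M,\varphi)\qquad\text{in }\bbQ_p .
\]
\end{theorem}

The new assertion is the limit formula. Towers with bounded mod $p$ homology were studied by Boston and Ellenberg \cite{BE} and by Calegari and Emerton \cite{CE}. The hypothesis can be certified on a single cover (\S\ref{par:criterion}). It holds for the tower of hyperbolic rational homology spheres of Calegari and Dunfield \cite{CD}, where the limit is a $3$-adic $L$-value up to an algebraic factor (\S\ref{par:CD}). The root of unity is just a sign if $p\leq3$, and in general it cannot be omitted (\S\ref{par:zeta}).

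If the mod $p$ homology is unbounded, then the module $\mathcal H=\varprojlim_nH_1(M_n;\bbZ_p)$ over $\cga{\bbZ_p}{G_0}$ contributes as well. Choose a finite based free resolution $P$ of $\mathcal H$. Let $\chi_n$ be the torsion of the complex $\Hom_{G_n}(P,\bbQ_p)$, provided that this complex is acyclic. For instance, if $P$ is a single square matrix, then $\chi_n$ is its determinant in the regular representation of $G_0/G_n$.

\begin{theorem}\label{thm:iwasawa}
Let $(M_n)$ be a $p$-adic tower of type $A_1$ which consists of rational homology three-spheres, and assume that $\vol_p(M,\varphi)\neq0$. Then $\chi_n$ is defined for all large $n$, and there is a root of unity $\zeta\in\bbZ_p^\times$ such that
\[
\lim_{n\to\infty}\frac{|H_1(M_n;\bbZ)|}{\chi_n\,|\Gamma:\Gamma_n|}=\zeta\,\vol_p(M,\varphi)\qquad\text{in }\bbQ_p^\times/\{\pm1\}.
\]
\end{theorem}

\subsubsection*{The $p$-adic Cheeger--M\"uller theorem}
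Both results come from a comparison which works in every dimension $d\geq2$. Let $V$ be a continuous finite dimensional representation of $G$ over $\bbQ_p$. The cells of $X_n$ determine the Reidemeister torsion $\tau(X_n;V)\in\det H^*(X_n;V)$. The Chevalley--Eilenberg complex, that is, the complex of equivariant $V$-valued differential forms on $G$, has a canonical torsion $\tau(\fg,V)\in\det H^*(\fg,V)$.

\begin{theorem}\label{thm:CM-intro}
Let $(X_n)$ be a $p$-adic tower with $d=\dim G\geq2$ and $\dim X\leq d$. Assume that the mod $p$ Betti numbers of the $X_n$ are bounded. Then the natural map $H^*(\fg,V)\to H^*(X_n;V)$ is bijective for large $n$. Under this identification
\[
\tau(X_n;V)=c_n\,\tau(\fg,V),
\]
where $c_n$ converges in $\bbQ_p^\times/\{\pm1\}$ to a root of unity.
\end{theorem}

This follows from Theorem \ref{thm:CM}, which applies to every finite based free resolution of $\bbZ_p$ over the Iwasawa algebra.

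\subsubsection*{Comparison with earlier work}
The $p$-adic convergence of class numbers in $\bbZ_p$-extensions goes back to Sinnott and Kisilevsky \cite{Kisilevsky}. Kionke \cite{Kionke} proved that the order of the prime-to-$p$ torsion in cohomology converges $p$-adically in every virtually pro-$p$ tower, and he evaluated the limit for certain groups $\bbZ^N\rtimes\bbZ$. We use his convergence theorem to remove a sign ambiguity in Theorem \ref{thm:volume}. Ueki and Yoshizaki \cite{UY} evaluated the limit for $\bbZ_p$-covers of knots. The deck groups in these evaluations are solvable. We know of no earlier evaluation along a tower which exhausts a hyperbolic three-manifold. Deninger \cite{Deninger} studied a different limit, of renormalized $p$-adic logarithms, under an expansiveness hypothesis which the trivial module does not satisfy.

Totaro \cite{Totaro} compared the Euler characteristics of a $p$-adic Lie group and of its Lie algebra. In our language this concerns the valuation of $c_n$. The volume formula requires the unit part of $c_n$, which depends on the resolution and is controlled only in the limit. We use Lazard's method of lifting a Koszul complex \cite{Lazard} and the description of the Lazard isomorphism by differentiation \cite{HK,Tamme}.

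\subsection{Outlook and open problems}
Our volume formulas do not cover towers with positive first Betti number or with vanishing $p$-adic volume, and they do not decide when the volume vanishes. They make no progress on the real conjecture of Bergeron and Venkatesh. It would also be interesting to interpret the factors $\chi_n$ of Theorem \ref{thm:iwasawa} in terms of $p$-adic families of automorphic forms.

\subsection*{Organization of the article}
\subsubsection*{Section \ref{sec:prelim}: Preliminaries and notation.}
We recall uniform groups, torsion and the Lazard isomorphism.
\subsubsection*{Section \ref{sec:koszul}: Almost abelian resolutions.}
For large $n$ the group $G_n$ has a resolution close to a Koszul complex. We compute its torsion on $G_{n+m}$ when $n$ is much larger than $m$.
\subsubsection*{Section \ref{sec:CM}: The comparison theorem.}
Passing from $G_n$ to $G_{n+m}$ almost erases the difference between any two resolutions. This gives Theorem \ref{thm:CM}.
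\subsubsection*{Section \ref{sec:towers}: Towers of covering spaces.}
We deduce the three theorems above.
\subsubsection*{Section \ref{sec:examples}: Examples.}
We treat congruence towers, the Calegari--Dunfield tower and symmetric powers.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{}
In Sections \ref{sec:prelim} to \ref{sec:CM} we fix a uniform pro-$p$ group $G_0$ of dimension $d\geq2$ and a continuous representation $V$ of $G_0$ of dimension $r$ over $\bbQ_p$. We choose a $G_0$-stable lattice $T\subseteq V$. The symbol $O(p^n)$ stands for a vector or matrix with entries in $p^{n-C}\bbZ_p$, where $C$ is independent of $n$. Thus $G_n$ acts on $T$ by matrices $1+O(p^n)$. From now on $\log$ is the $p$-adic logarithm. Modules are left modules, and homomorphisms and group cohomology are continuous.

\subsection{Uniform groups}\label{par:uniform}
The following facts can be found in \cite[Chapters 4, 7 and 9]{DDMS} and \cite[Chapter V]{Lazard}. Let $\fl=\log G_0\subseteq\fg$ be the Lie lattice of $G_0$, and choose a basis $Y_1,\dots,Y_d$ of it. The group $G_n=\exp(p^n\fl)$ is uniform. The map $h\mapsto p^{-n}\log h$ induces a group isomorphism
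\begin{equation}\label{eq:abelian}
G_n/G_{2n}\cong\fl/p^n\fl .
\end{equation}

Let $H$ be uniform with generators $x_1,\dots,x_d$, and put $b_j=x_j-1$. The Iwasawa algebra $\Lambda(H)=\cga{\bbZ_p}{H}$ is a complete noetherian local domain of finite global dimension. Hence every finitely generated module has a finite resolution by finitely generated free modules. If $\fm$ is the maximal ideal, then the monomials $p^{a_0}b_1^{a_1}\cdots b_d^{a_d}$ of total degree $k$ form an $\bbF_p$-basis of $\fm^k/\fm^{k+1}$. Finally, $H$ is a Poincar\'e duality group: over $\overline\Lambda=\cga{\bbF_p}{H}$, the group $\Ext^a_{\overline\Lambda}(\bbF_p,\overline\Lambda)$ is $\bbF_p$ for $a=d$ and zero otherwise.

\subsection{Torsion}\label{par:torsion}
Let $C$ be a finite cochain complex of finite dimensional vector spaces. The line $\bigotimes_i(\det C^i)^{(-1)^i}$ is canonically isomorphic, up to sign, to
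\[
\det H^*(C)=\bigotimes_i(\det H^i(C))^{(-1)^i}.
\]
Bases of the $C^i$ therefore define a non-zero element $\tau(C)\in\det H^*(C)$, the \emph{torsion}. It is a scalar if $C$ is acyclic. \emph{All identities between torsions are understood up to sign.} We use three standard rules; see \cite{Milnor,Turaev}.
\begin{enumerate}
\item[(T1)] An isomorphism $f\colon C\to D$ of based complexes sends $\tau(C)$ to $\prod_i(\det f^i)^{(-1)^i}\,\tau(D)$.
\item[(T2)] Torsion is multiplicative in short exact sequences with compatible bases.
\item[(T3)] Let $C^i=A^i\oplus B^i$ be decompositions along subsets of the bases. If all components $d^i_{AB}\colon A^i\to B^{i+1}$ of the differential are bijective, then $C$ is acyclic and $\tau(C)=\prod_i(\det d^i_{AB})^{(-1)^i}$.
\end{enumerate}

\subsection{The torsion of a resolution}\label{par:resolution}
A \emph{based resolution} for a uniform group $H$ is a finite resolution $F$ of $\bbZ_p$ by finitely generated free $\Lambda(H)$-modules with chosen bases. Since $\bbZ_p$ is a torsion module,
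\begin{equation}\label{eq:euler}
\sum_i(-1)^i\operatorname{rank}F_i=0 .
\end{equation}
For a finite dimensional representation $W$ of $H$ we put
\[
\tau(F;H,W)=\tau(\Hom_H(F,W))\in\det H^*(H,W).
\]
By \eqref{eq:euler} this does not depend on the basis of $W$. For an open normal subgroup $U\leq H$, coset representatives make $F$ a based complex over $\Lambda(U)$. The resulting torsion $\tau(F;U,W)$ is independent of the representatives, again by \eqref{eq:euler}.

Let $Q=H/U$, and let $C(Q,W)$ be the space of functions $f\colon Q\to W$ with the action $(hf)(q)=hf(h^{-1}q)$. Evaluation at $1\in Q$ is an isomorphism $\Hom_H(F,C(Q,W))\to\Hom_U(F,W)$. It is given by the same matrix on every free summand of rank one. So (T1) and \eqref{eq:euler} yield
\begin{equation}\label{eq:shapiro}
\tau(F;U,W)=\tau(F;H,C(Q,W)).
\end{equation}
Under this isomorphism, the inclusion of the constant functions induces restriction from $H$ to $U$.

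\subsection{The torsion of a Lie algebra}
Bases of $\fg$ and $V$ give a basis of the Chevalley--Eilenberg complex $C^*(\fg,V)=\Hom(\bigwedge^*\fg,V)$. We denote its torsion by $\tau(\fg,V)$. Since $d\geq2$, we have
\begin{equation}\label{eq:binomial}
\sum_i(-1)^i\binom di=\sum_i(-1)^i\binom{d-1}{i}=\sum_i(-1)^i\,i\binom di=0 .
\end{equation}
By (T1) and the first two identities, $\tau(\fg,V)$ is independent of both bases.

\subsection{The Lazard isomorphism}\label{par:lazard}
For a locally analytic inhomogeneous cochain $c\colon G_n^i\to V$ define $\Phi(c)\in C^i(\fg,V)$ by
\[
\Phi(c)(Z_1,\dots,Z_i)=\sum_{\pi\in S_i}\sgn(\pi)\,
\frac{\partial^i}{\partial t_1\cdots\partial t_i}\Big|_{t=0}
c\bigl(e^{t_1Z_{\pi(1)}},\dots,e^{t_iZ_{\pi(i)}}\bigr).
\]
The next theorem is due to Lazard \cite[V.2.3.10, V.2.4.10]{Lazard}. For the description of the isomorphism by $\Phi$, see \cite[\S1.4]{HK} and \cite{Tamme}.

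\begin{theorem*}
For large $n$, the locally analytic cochains compute $H^*(G_n,V)$, and the cochain map $\Phi$ induces an isomorphism $H^*(G_n,V)\cong H^*(\fg,V)$.
\end{theorem*}

These isomorphisms commute with restriction, and we treat them as identifications. For a based resolution $F$ for $G_k$ and large $n\geq k$, define $c_n(F)\in\bbQ_p^\times/\{\pm1\}$ by
\[
\tau(F;G_n,V)=c_n(F)\,\tau(\fg,V).
\]

We also need an inverse of $\Phi$ on cochains. Let $\mathcal O^*$ be the complex of germs at the identity of analytic cochains which are \emph{normalized}, meaning that they vanish whenever one argument is $1$. Normalization does not change cohomology and direct limits are exact. Thus $\Phi\colon\mathcal O^*\to C^*(\fg,V)$ is a quasi-isomorphism. It is surjective, because it sends $\frac1{i!}\alpha(\log g_1,\dots,\log g_i)$ to $\alpha$. A surjective quasi-isomorphism of complexes of vector spaces splits. We fix a cochain map
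\[
S\colon C^*(\fg,V)\to\mathcal O^*\qquad\text{with}\qquad\Phi\circ S=\mathrm{id}.
\]
Its source is finite dimensional. For large $n$ it therefore defines a cochain map into the cochains of $G_n$, and this map induces the inverse of the Lazard isomorphism.

\section{Almost abelian resolutions}\label{sec:koszul}

\subsection{}
Let $n\geq d+3$. In this section we write $H=G_n$ and $\Lambda=\Lambda(H)$, and we use the generators $x_j=\exp(p^nY_j)$. By \eqref{eq:abelian}, every commutator in $H$ has the form $h^{p^n}$ with $h\in H$. Since $h^{p^n}-1\in\fm^n$, the ring $\Lambda/\fm^n$ is commutative. It follows from \S\ref{par:uniform} that $\operatorname{gr}_{\fm}\Lambda$ is the polynomial ring $\bbF_p[t_0,\dots,t_d]$ on the classes of $p,b_1,\dots,b_d$.

Let $K_i$ be the free $\Lambda$-module with basis $e_J$, where $J=\{j_1<\dots<j_i\}$ runs over the $i$-element subsets of $\{1,\dots,d\}$. Define $\Lambda$-linear maps by
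\[
\delta e_J=\sum_{a=1}^i(-1)^{a-1}b_{j_a}e_{J\setminus\{j_a\}} .
\]
Then $\delta^2\equiv0\bmod\fm^n$. We run Lazard's lifting argument and keep track of the precision.

\begin{lemma}\label{lem:koszul}
There are differentials $\partial\equiv\delta\bmod\fm^{n-d}$ which make $K$, with the usual augmentation $K_0=\Lambda\to\bbZ_p$, a based resolution for $H$.
\end{lemma}
\begin{proof}
We construct $\partial_i\colon K_i\to K_{i-1}$ with $\partial_i\equiv\delta\bmod\fm^{n+1-i}$, starting from $\partial_1=\delta$. Filter $K_l$ by the submodules $\fm^{k-l}K_l$, and filter $\bbZ_p$ by the ideals $p^k\bbZ_p$.

Suppose that $K_i\to\dots\to K_0\to\bbZ_p$ has been made into a complex, where $1\leq i<d$. Its differentials agree with $\delta$ modulo $\fm^2$. The associated graded complex is therefore a truncation of the Koszul resolution of $\bbF_p[t_0]$ over $\bbF_p[t_0,\dots,t_d]$, and so it is exact in degree $i-1$. By successive approximation and completeness, every cycle in $\fm^{k+1}K_{i-1}$ is the boundary of an element of $\fm^kK_i$.

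For $|J|=i+1$, the element $\partial_i\delta e_J$ is a cycle in $\fm^{n+1-i}K_{i-1}$. Write it as $\partial_iz_J$ with $z_J\in\fm^{n-i}K_i$, and put $\partial_{i+1}e_J=\delta e_J-z_J$. This completes the induction. The final augmented complex is exact, since its associated graded complex is exact.
\end{proof}

We denote this resolution by $K^{(n)}$.

\begin{proposition}\label{prop:bottom}
We have $c_n(K^{(n)})=1+O(p^n)$.
\end{proposition}
\begin{proof}
\emph{Step 1: A map to the bar resolution.}
Let $B_i=\cga{\bbZ_p}{H^{i+1}}$ be the completed bar resolution. It has the contraction $\sigma(a_0[a_1|\cdots|a_i])=[a_0|a_1|\cdots|a_i]$. The rules $\theta(e_\emptyset)=[\,]$ and $\theta(e_J)=\sigma\theta(\partial e_J)$ define a $\Lambda$-linear chain map $\theta\colon K\to B$ over the identity of $\bbZ_p$. Explicitly, $\theta(e_J)=1\otimes\mu_J$ for a measure $\mu_J\in\cga{\bbZ_p}{H^i}$, and
\[
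\mu_J=\sum_I\lambda_{JI}\otimes\mu_I\qquad\text{if}\qquad\partial e_J=\sum_I\lambda_{JI}e_I .
\]
Put $s=n-d$. By induction, the image of $\mu_J$ in $(\Lambda/\fm^s)^{\otimes i}$ is
\begin{equation}\label{eq:shuffle}
\sum_{\pi\in S_i}\sgn(\pi)\,b_{j_{\pi(1)}}\otimes\dots\otimes b_{j_{\pi(i)}} .
\end{equation}
For a cochain $c\colon H^i\to V$ we have $(\theta^*c)(e_J)=\int c\,d\mu_J$.

\medskip
\emph{Step 2: Multilinear cochains.}
Put $a(h)=p^{-n}\log h\in\fl$. By \eqref{eq:abelian}, $a$ is a homomorphism modulo $p^{s-1}$. Its linear extension $\Lambda\to\fl/p^{s-1}\fl$ therefore kills $1$ and the square of the augmentation ideal $\mathcal I$. It also kills $\fm^s\subseteq p^s\bbZ_p+p^{s-1}\mathcal I+\mathcal I^2$, and it sends $b_j$ to $Y_j$. For a fixed multilinear map $\beta\colon\fg^i\to V$, formula \eqref{eq:shuffle} now gives
\[
\int\beta\bigl(a(h_1),\dots,a(h_i)\bigr)\,d\mu_J
=\sum_{\pi\in S_i}\sgn(\pi)\,\beta\bigl(Y_{j_{\pi(1)}},\dots,Y_{j_{\pi(i)}}\bigr)+O(p^n).
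\]

\medskip
\emph{Step 3: The determinant of the Lazard isomorphism.}
Let $\alpha\in C^i(\fg,V)$. Expand $S\alpha$ as a convergent power series in the logarithms of its $i$ arguments. Since $S\alpha$ is normalized, each monomial involves every argument. So the series is a multilinear map $\beta$ plus terms of degree greater than $i$. The identity $\Phi(S\alpha)=\alpha$ says that the alternating sum of the permutations of $\beta$ is $\alpha$. Uniformly on $H^i$ we have
\[
(S\alpha)(h_1,\dots,h_i)=p^{ni}\Bigl(\beta\bigl(a(h_1),\dots,a(h_i)\bigr)+O(p^n)\Bigr).
\]
The measure $\mu_J$ is $\bbZ_p$-valued, and Step 2 yields
\[
(\theta^*S\alpha)(e_J)=p^{ni}\bigl(\alpha(Y_{j_1},\dots,Y_{j_i})+O(p^n)\bigr).
\]
Thus the cochain map $\theta^*S\colon C^*(\fg,V)\to\Hom_H(K,V)$ has the matrix $p^{ni}(1+O(p^n))$ in degree $i$. For large $n$ it is an isomorphism of complexes, and it induces our identification in cohomology. We apply (T1). The powers of $p$ cancel by the last identity in \eqref{eq:binomial}.
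\end{proof}

\begin{proposition}\label{prop:shift}
For every fixed $m\geq0$ we have $\lim_{n\to\infty}c_{n+m}(K^{(n)})=1$.
\end{proposition}
\begin{proof}
Let $n\geq m$. The generators $x_j$ identify $Q=G_n/G_{n+m}$ with $(\bbZ/p^m\bbZ)^d$, independently of $n$. Over the field $E=\bbQ_p(\mu_{p^m})$, the representation $C(Q,V)$ is the direct sum of the twists $V\otimes\psi$, where $\psi$ runs over the characters of $Q$. The summand with $\psi=1$ consists of the constant functions. By \eqref{eq:shapiro} and Proposition \ref{prop:bottom}, it suffices to prove the following: for $\psi\neq1$ and large $n$, the complex $\Hom_H(K,V\otimes\psi)$ is acyclic, and its torsion tends to $1$.

Let $\varpi$ be a uniformizer of $E$. For large $n$, the ideal $\fm$ acts on the lattice spanned by $T$ in $V\otimes\psi$ through matrices divisible by $\varpi$. So the contribution of $\partial-\delta$ to the differential is divisible by $\varpi^{n-d}$. Moreover, the action of $b_j$ tends to the scalar $\psi(x_j)-1$.

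Choose $j$ with $y=\psi(x_j)-1\neq0$. Let $A^i$ consist of the cochains supported on the $e_J$ with $j\notin J$, and let $B^i$ consist of those supported on the other basis elements. The component $A^i\to B^{i+1}$ of the differential tends to a diagonal matrix of size $r\binom{d-1}{i}$ with entries $\pm y$. The claim follows from (T3) and \eqref{eq:binomial}.
\end{proof}

\section{The comparison theorem}\label{sec:CM}

We now pass from $K^{(n)}$ to an arbitrary resolution. We have no control over the Whitehead torsion of the comparison map. What makes this harmless is that the next estimate holds uniformly for all units.

\begin{lemma}\label{lem:norm}
Let $Q=(\bbZ/p^m\bbZ)^d$ and $u\in\bbZ_p[Q]^\times$. Let $N(u)\in\bbZ_p^\times$ be the determinant of multiplication by $u$ on $\bbZ_p[Q]$. Then
\[
\log N(u)\in p^{(d-1)m}\bbZ_p .
\]
\end{lemma}
\begin{proof}
Modulo $p$, the element $u^{p^m}$ is a non-zero scalar. Hence $v=u^{(p-1)p^{m+1}}$ lies in $1+p^2\bbZ_p[Q]$, and $\log v\in p^2\bbZ_p[Q]$. The trace of an element of $\bbZ_p[Q]$ in the regular representation is divisible by $|Q|=p^{dm}$. Therefore
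\[
(p-1)p^{m+1}\log N(u)=\tr(\log v)\in p^{dm+2}\bbZ_p.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:CM}
Let $G_0$ be a uniform group of dimension $d\geq2$, let $V$ be a continuous finite dimensional representation over $\bbQ_p$, and let $F$ be a based resolution for $G_0$. Then
\[
c_n(F)=\tau(F;G_n,V)/\tau(\fg,V)
\]
converges in $\bbQ_p^\times/\{\pm1\}$ to a root of unity.
\end{theorem}
\begin{proof}
Regard $F$ as a based resolution for $H=G_n$. Choose a homotopy equivalence $K^{(n)}\to F$ over the identity of $\bbZ_p$. Its mapping cone is based and contractible. The sum of its differential and a contraction is an isomorphism from the odd part to the even part, and this matrix computes the torsion of the cone with any coefficients. By (T2), this matrix or its inverse is an element $A_n\in\GL_k(\Lambda(H))$ such that
\[
\tau(F;H,W)=\det(A_n\,|\,W^k)\;\tau(K^{(n)};H,W)
\]
for all finite dimensional representations $W$ of $H$. The size $k$ depends on $n$.

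Fix $m\geq0$, let $n$ be large, and put $Q=G_n/G_{n+m}$. By \eqref{eq:shapiro},
\begin{equation}\label{eq:compare}
c_{n+m}(F)=D_{n,m}\;c_{n+m}(K^{(n)}),\qquad D_{n,m}=\det\bigl(A_n\,|\,C(Q,T)^k\bigr)\in\bbZ_p^\times .
\end{equation}
The group $H$ acts trivially on $T$ modulo $p^{n-C}$, for a constant $C$. So the $\Lambda(H)$-modules $C(Q,T)$ and $\bbZ_p[Q]^r$ are isomorphic modulo $p^{n-C}$. Let $u_n\in\bbZ_p[Q]^\times$ be the determinant of the image of $A_n$ over the commutative ring $\bbZ_p[Q]$. Then
\[
D_{n,m}\equiv N(u_n)^r\pmod{p^{n-C}}.
\]
Lemma \ref{lem:norm} and Proposition \ref{prop:shift} show that, for all large $n$, the number $c_{n+m}(F)$ is a unit whose logarithm lies in $p^{(d-1)m}\bbZ_p$. Since $m$ is arbitrary and $d\geq2$, we obtain $\log c_n(F)\to0$. For $p=2$ this proves the theorem.

For odd $p$, it remains to see that $c_n(F)$ is eventually constant modulo $p$, up to sign. The pro-$p$ group $H$ acts unipotently on $C(Q,T/pT)$. If $\varepsilon$ denotes the augmentation, then
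\[
D_{n,m}\equiv(\det\varepsilon(A_n))^{rp^{dm}}\equiv(\det\varepsilon(A_n))^{r}\pmod p .
\]
The right hand side is independent of $m$. Using \eqref{eq:compare} with $m=0$ and $m=1$, we find that $c_{n+1}(F)\equiv\pm c_n(F)\bmod p$ for large $n$.
\end{proof}

\section{Towers of covering spaces}\label{sec:towers}

\subsection{The completed chain complex}\label{par:chains}
Let $(X_n)$ be a $p$-adic tower with $d=\dim G\geq2$, and let $\widetilde X$ be the universal cover. Put $\Lambda=\Lambda(G_0)$ and
\[
C=\Lambda\otimes_{\bbZ[\Gamma_0]}C_*(\widetilde X)=\varprojlim_nC_*(X_n;\bbZ_p).
\]
Lifts of the cells of $X_0$ form a basis of $C$. By compactness $H_j(C)=\varprojlim_nH_j(X_n;\bbZ_p)$, and likewise modulo $p$. In particular $H_0(C)=\bbZ_p$.

We choose coset representatives for $G_n$ in the dense subgroup $\varphi(\Gamma_0)$. Then $\Hom_{G_n}(C,V)$ is the cellular cochain complex of $X_n$ with coefficients in $V$, with a cellular basis. Its torsion is $\tau(X_n;V)$. Other lifts of the cells of $X_n$ change this torsion by the determinant of an element of $G_n$ on $V$, which tends to $1$. If $F$ is a resolution of $\bbZ_p$, then any chain map $C\to F$ over the identity of $\bbZ_p$ induces $\varphi^*\colon H^*(G_n,V)\to H^*(X_n;V)$.

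The next lemma is a duality argument of the kind used for three-manifolds in \cite{CE}.

\begin{lemma}\label{lem:bounded}
If $\dim X\leq d$ and the mod $p$ Betti numbers of the $X_n$ are bounded, then $C$ is a based resolution for $G_0$.
\end{lemma}
\begin{proof}
Put $\overline C=C/pC$. Each $H_b(\overline C)$ is an inverse limit of spaces of bounded dimension, so it is finite. A finite $\overline\Lambda$-module is an iterated extension of copies of $\bbF_p$. By \S\ref{par:uniform}, the group $\Ext^a(H_b(\overline C),\overline\Lambda)$ vanishes for $a\neq d$ and has the same order as $H_b(\overline C)$ for $a=d$. The universal coefficient spectral sequence gives
\[
H^{d+b}\bigl(\Hom_{\overline\Lambda}(\overline C,\overline\Lambda)\bigr)\cong\Ext^d_{\overline\Lambda}(H_b(\overline C),\overline\Lambda).
\]
The left side is zero for $b>0$, because $\dim X\leq d$. So $H_b(\overline C)=0$ for $b>0$. Since $H_b(C)/pH_b(C)$ embeds in $H_b(\overline C)$, Nakayama's lemma gives $H_b(C)=0$.
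\end{proof}

\subsection{Proof of Theorem \ref{thm:CM-intro}}
By Lemma \ref{lem:bounded}, the map $\varphi^*$ is bijective and $\tau(X_n;V)=\tau(C;G_n,V)$. Apply Theorem \ref{thm:CM} with $F=C$. \qed

\subsection{Two torsion elements}\label{par:two}
Suppose now that $\fg$ is simple of dimension three and that $V=\bbQ_p$. The cohomology of $\fg$ is spanned by $1$ and $\nu$. Both classes are invariant under all automorphisms of $\fg$. Hence $\nu$ defines a class in $H^3(G,\bbQ_p)=H^3(G_n,\bbQ_p)^G$, as claimed in the introduction.

The only non-zero differential of $C^*(\fg,\bbQ_p)$ is $\fg^*\to\bigwedge^2\fg^*$, the dual of the bracket. Its determinant is $\pm\nu(Y_1,Y_2,Y_3)$. Indeed, a change of basis of $\fg$ multiplies both numbers by its determinant. So we may extend scalars and use the standard basis $h,e,f$ of $\fsl_2$, where both numbers are $\pm4$. It follows that
\begin{equation}\label{eq:tau-lie}
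\tau(\fg,\bbQ_p)=1\otimes\nu^{-1}\in H^0\otimes(H^3)^{-1}.
\end{equation}

Let $N$ be an oriented rational homology three-sphere, and let $o_N\in H^3(N;\bbZ)$ satisfy $\langle o_N,[N]\rangle=1$. The only torsion in the cohomology of $N$ is $H^2(N;\bbZ)\cong H_1(N;\bbZ)$. Bringing the cellular cochain complex into Smith normal form, we obtain
\begin{equation}\label{eq:tau-top}
\tau(N;\bbQ_p)=|H_1(N;\bbZ)|^{-1}\,\bigl(1\otimes o_N^{-1}\bigr).
\end{equation}

\subsection{Proof of Theorem \ref{thm:iwasawa}}
Let $C$ be the complex of \S\ref{par:chains} for $M$. We have $H_1(C)=\mathcal H$. Moreover $H_2(C)=0$, because $H_2(M_n;\bbZ)=0$. Finally $H_3(C)=0$, because each map $M_{n+1}\to M_n$ has degree $p^3$.

Let $P[k]$ denote the complex with $P[k]_i=P_{i-k}$. Since $C$ is exact above degree one, there is a chain map $P[1]\to C$ which induces the identity of $\mathcal H$. Its mapping cone $F$ is a based resolution for $G_0$. There is an exact sequence with compatible bases
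\[
0\longrightarrow C\longrightarrow F\longrightarrow P[2]\longrightarrow0 .
\]
Apply $\Hom_{G_n}(-,\bbQ_p)$ for large $n$. The resulting map $\varphi^*\colon H^*(G_n,\bbQ_p)\to H^*(M_n;\bbQ_p)$ satisfies
\[
\varphi^*1=1,\qquad\varphi^*\nu=|\Gamma:\Gamma_n|\vol_p(M,\varphi)\,o_{M_n}.
\]
By our assumptions it is bijective. Hence $\Hom_{G_n}(P,\bbQ_p)$ is acyclic and $\chi_n$ is defined. A shift by two does not change torsion, so (T2) gives
\[
\varphi^*\tau(F;G_n,\bbQ_p)=\chi_n\,\tau(M_n;\bbQ_p).
\]
Inserting \eqref{eq:tau-lie} and \eqref{eq:tau-top}, we find
\[
\frac{|H_1(M_n;\bbZ)|}{\chi_n\,|\Gamma:\Gamma_n|}=\pm\,c_n(F)^{-1}\vol_p(M,\varphi).
\]
Theorem \ref{thm:CM} finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:volume}}
By Poincar\'e duality, all mod $p$ Betti numbers of the $M_n$ are bounded. Lemma \ref{lem:bounded} shows that $\mathcal H=0$ and that $H^*(\fg,\bbQ_p)\to H^*(M_n;\bbQ_p)$ is bijective for large $n$. Thus $\vol_p(M,\varphi)\neq0$, and $M_n$ is a rational homology sphere for large $n$. By transfer the latter holds for all $n$.

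Put $a_n=|H_1(M_n;\bbZ)|/|\Gamma:\Gamma_n|$. Theorem \ref{thm:iwasawa} with $P=0$ shows that $a_n$ converges up to sign to $\zeta\vol_p(M,\varphi)$. In particular the valuation of $a_n$ is eventually constant. So, for large $n$, the number $a_n$ is a fixed multiple of the prime-to-$p$ part of $|H_1(M_n;\bbZ)|$, which is $|H^2(M_n;\bbZ[1/p])|$.

Kionke's theorem \cite[Theorem 1.1(ii)]{Kionke} states that the orders of the groups $\tors H^j(X_n;\bbZ[1/p])$ converge in $\bbZ_p$. It applies whenever the covers $X_n$ of a finite complex come from a chain of open normal subgroups, with trivial intersection, in a virtually pro-$p$ completion of the fundamental group. Hence $(a_n)$ converges in $\bbQ_p$. Its limit is $\pm\zeta\vol_p(M,\varphi)$, and we absorb the sign into $\zeta$. \qed

\section{Examples}\label{sec:examples}

\subsection{Principal congruence towers}\label{par:criterion}
Let $p$ be odd, let $M$ be a closed connected oriented three-manifold, and let $\varphi\colon\pi_1(M)\to\SL_2(\bbZ_p)$ have dense image. Write $M(p^n)$ for the cover with deck group $\SL_2(\bbZ/p^n\bbZ)$. The hypothesis of the next result is a variant of the criterion in \cite{BE}.

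\begin{corollary*}
Suppose that $H_1(M(p);\bbZ)$ is finite of order not divisible by $p^4$. Then, for some root of unity $\zeta$,
\[
\lim_{n\to\infty}\frac{|H_1(M(p^n);\bbZ)|}{|\SL_2(\bbZ/p^n\bbZ)|}=\zeta\,\vol_p(M,\varphi).
\]
\end{corollary*}
\begin{proof}
Let $G_0$ be the congruence subgroup of level $p$. Its abelianization is $(\bbZ/p\bbZ)^3$, so the hypothesis forces $H_1(M_0;\bbZ_p)\cong(\bbZ/p\bbZ)^3$. Hence $H^1(G_0,\bbF_p)\to H^1(M_0;\bbF_p)$ is bijective, and the Bockstein is injective on both groups. The space $H^2(G_0,\bbF_p)$ has dimension three, so it consists of Bocksteins. It therefore injects into $H^2(M_0;\bbF_p)$.

Let $R$ be the kernel of the surjection from the pro-$p$ completion of $\Gamma_0$ onto $G_0$. The inflation-restriction sequence now gives $H^1(R,\bbF_p)^{G_0}=0$, and so $R=1$. Thus $H_1(M_n;\bbF_p)=H_1(G_n,\bbF_p)$ has dimension three for all $n$, and Theorem \ref{thm:volume} applies.
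\end{proof}

\subsection{The Calegari--Dunfield tower}\label{par:CD}
Let $D$ be the quaternion algebra over $\bbQ(\sqrt{-2})$ which ramifies exactly at the two primes $\pi,\bar\pi$ above $3$. Let $B\subseteq D$ be a maximal order. Define $\Gamma_n$ to be the group of norm one elements of $B$ which are congruent to $1$ modulo $\pi^{n+1}B$. The closed hyperbolic manifolds $M_n=\mathbb H^3/\Gamma_n$ are the even levels of the tower in \cite{CD}.

The closure $G_0$ of $\Gamma_0$ in $D_\pi^\times$ is uniform of type $A_1$. Boston and Ellenberg \cite{BE} show that the pro-$3$ completion of $\Gamma_0$ is powerful with three generators. It follows that $\dim H_1(M_n;\bbF_3)\leq3$. Theorem \ref{thm:volume} gives, unconditionally,
\[
\lim_{n\to\infty}27^{-n}\,|H_1(M_n;\bbZ)|=\pm\vol_3(M_0,\varphi)\neq0\qquad\text{in }\bbQ_3 .
\]

Known results identify the right hand side. Let $\chi$ be the quadratic character of $\bbQ(\sqrt{-2})$ and let $\omega$ be the Teichm\"uller character. The space $K_3(\bbZ[\sqrt{-2}])\otimes\bbQ$ is a line. The $3$-adic Borel regulator maps it onto $\bbQ\cdot\sqrt{-2}\,L_3(2,\chi\omega^{-1})$. This combines the comparison with the syntomic regulator \cite{HK}, the evaluation of that regulator on cyclotomic elements \cite{BdJ}, and Coleman's formula \cite{Coleman}. The action of $\Gamma_0$ on $B\cong\bbZ[\sqrt{-2}]^4$ sends $[M_0]$ to a class in this line, whose regulator is a non-zero rational multiple of $\vol_3(M_0,\varphi)$. Consequently
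\[
\lim_{n\to\infty}27^{-n}\,|H_1(M_n;\bbZ)|\in\bbQ^\times\cdot\sqrt{-2}\,L_3(2,\chi\omega^{-1}).
\]

\subsection{The root of unity}\label{par:zeta}
In the situation of Theorem \ref{thm:volume}, assume that $G=G_0$. Replace $M$ by its connected sum with a lens space whose fundamental group has order $\ell$ prime to $p$, and extend $\varphi$ trivially. The $p$-adic volume and the mod $p$ Betti numbers do not change. The order of $H_1(M_n;\bbZ)$ is multiplied by $\ell^{p^{3n}}$, which converges to the Teichm\"uller representative of $\ell$. So, for odd $p$, every root of unity in $\bbZ_p$ occurs as $\zeta$ as soon as one does.

\subsection{Symmetric powers}
With non-trivial coefficients, the limit is independent of the manifold up to a root of unity.

\begin{corollary*}
In the situation of Theorem \ref{thm:volume}, let $G$ be open in $\SL_2(\bbZ_p)$ and let $V=\Sym^k\bbQ_p^2$ with $k\geq1$. Then $H^*(M_n;V)=0$ for large $n$, and for some root of unity $\zeta$,
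\[
\lim_{n\to\infty}\tau(M_n;V)=\zeta\,\Bigl(\frac{k}{k+2}\Bigr)^2\qquad\text{in }\bbQ_p^\times/\{\pm1\}.
\]
\end{corollary*}
\begin{proof}
We have $H^*(\fsl_2,V)=0$. By Theorem \ref{thm:CM-intro} it suffices to compute $\tau(\fsl_2,V)$. Write $C^*(\fsl_2,V)=A\oplus(h^*\wedge A)$, where $A$ is the kernel of contraction with $h$. Decompose the complex into weight spaces for $h$. By Cartan's formula, the component $A_w\to h^*\wedge A_w$ of the differential in weight $w$ is multiplication by $w$. The Euler characteristics of the $A_w$ are the coefficients of
\[
(1-q^2)(1-q^{-2})(q^k+q^{k-2}+\dots+q^{-k})=q^k+q^{-k}-q^{k+2}-q^{-k-2}.
\]
By (T3), the non-zero weights contribute $k^2/(k+2)^2$ in total. In weight zero, $A_0$ is the relative complex $C^*(\fsl_2,\bbQ_ph;V)$. It is acyclic, because the Casimir element is invertible on $V$. The quotient by $A_0$ is a shift of $A_0$ by one, so these two contributions cancel by (T2).
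\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013).

\bibitem{BdJ} A.~Besser and R.~de Jeu, \emph{The syntomic regulator for the $K$-theory of fields}, Ann. Sci. \'Ecole Norm. Sup. \textbf{36} (2003).

\bibitem{BE} N.~Boston and J.~S.~Ellenberg, \emph{Pro-$p$ groups and towers of rational homology spheres}, Geom. Topol. \textbf{10} (2006), 331--334.

\bibitem{CD} F.~Calegari and N.~M.~Dunfield, \emph{Automorphic forms and rational homology $3$-spheres}, Geom. Topol. \textbf{10} (2006), 295--329.

\bibitem{CE} F.~Calegari and M.~Emerton, \emph{Mod-$p$ cohomology and $p$-adic analytic towers of $3$-manifolds}, Groups Geom. Dyn. \textbf{5} (2011).

\bibitem{Cheeger} J.~Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. \textbf{109} (1979).

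\bibitem{Coleman} R.~F.~Coleman, \emph{Dilogarithms, regulators and $p$-adic $L$-functions}, Invent. Math. \textbf{69} (1982).

\bibitem{Deninger} C.~Deninger, \emph{$p$-adic limits of renormalized logarithmic Euler characteristics}, Groups Geom. Dyn. \textbf{14} (2020).

\bibitem{DDMS} J.~D.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, second edition, Cambridge University Press, 1999.

\bibitem{HK} A.~Huber and G.~Kings, \emph{A $p$-adic analogue of the Borel regulator and the Bloch--Kato exponential map}, J. Inst. Math. Jussieu \textbf{10} (2011); arXiv:math/0612611.

\bibitem{Kionke} S.~Kionke, \emph{On $p$-adic limits of topological invariants}, J. Lond. Math. Soc. \textbf{102} (2020); arXiv:1811.00356.

\bibitem{Kisilevsky} H.~Kisilevsky, \emph{A generalization of a result of Sinnott}, Pacific J. Math. \textbf{181} (1997).

\bibitem{Lazard} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

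\bibitem{Liu} Y.~Liu, \emph{Finite quotients, arithmetic invariants, and hyperbolic volume}, arXiv:2105.01022.

\bibitem{Milnor} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. \textbf{72} (1966).

\bibitem{Muller} W.~M\"uller, \emph{Analytic torsion and $R$-torsion of Riemannian manifolds}, Adv. Math. \textbf{28} (1978).

\bibitem{Ozaki} M.~Ozaki, \emph{On the $p$-adic limit of class numbers along a pro-$p$-extension}, preprint, 2023.

\bibitem{Tamme} G.~Tamme, \emph{On an analytic version of Lazard's isomorphism}, Algebra Number Theory \textbf{9} (2015).

\bibitem{Totaro} B.~Totaro, \emph{Euler characteristics for $p$-adic Lie groups}, Publ. Math. IH\'ES \textbf{90} (1999).

\bibitem{Turaev} V.~Turaev, \emph{Introduction to combinatorial torsions}, Birkh\"auser, 2001.

\bibitem{UY} J.~Ueki and H.~Yoshizaki, \emph{The $p$-adic limits of class numbers in $\bbZ_p$-towers}, arXiv:2210.06182.

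\end{thebibliography}

\end{document}
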